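\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[textwidth=14cm,centering]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cexp}{\C_{\exp}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\subs}{\subseteq}
\newcommand{\minus}{\smallsetminus}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tor}{Tor}

\theoremstyle{plain}
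\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\title[Translates of rotund varieties]{Almost every translate of a rotund variety meets the graph of complex exponentiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Zilber's exponential-algebraic closedness conjecture for almost every translate of an arbitrary rotund variety. The exceptional translates form a set of Hausdorff codimension at least~$2$. When the additive projection of the variety is nondegenerate, of any dimension, we prove that there are no exceptions.
\end{abstract}

\maketitle

Zilber conjectured that the complex exponential field $\Cexp$ is isomorphic to his pseudo-exponential field $\B$ \cite{Zilber}. A number of individual properties have been verified on both sides. For example, $\Q$ has no universal definition in $\Cexp$, by a theorem of Marker \cite{Marker}, and none in $\B$, by a theorem of Kirby \cite{KirbyQ}. The conjecture itself asks for two things: Schanuel's conjecture, and the solvability of systems of exponential equations which are not overdetermined. This paper is about the second.

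Put $T^n=(\C^\times)^n$ and $G^n=\C^n\times T^n$, with coordinates $(z,w)$. An $r\times n$ integer matrix $L$ gives a map $G^n\to G^r$, $(z,w)\mapsto(Lz,w^L)$. An irreducible closed subvariety $V\subs G^n$ is \emph{rotund} if $\dim LV\ge\rk L$ for all $L$. It is \emph{free} if neither $m\cdot z$ nor $w^m$ is constant on $V$ for any non-zero $m\in\Z^n$. The \emph{exponential-algebraic closedness conjecture} says that every free rotund variety contains a point $(z,e^z)$. Bays and Kirby showed that it implies the quasiminimality of $\Cexp$ \cite{BK}.

Let $Z$ be the Zariski closure of the projection of $V$ to $\C^n$. The conjecture was proved for $\dim Z=n$ by Brownawell and Masser \cite{BM} (see also \cite{AKM}), and for $\dim Z=1$ by Mantova and Masser \cite{MM}. Gallinaro proved it for the product of a linear space with a subvariety of $T^n$ \cite{Gallinaro}. For an arbitrary rotund $V$ one can consider the set of $c\in T^n$ such that $V$ contains a point $(z,ce^z)$. The conjecture predicts that this is all of $T^n$ when $V$ is free. Kirby showed that it has non-empty interior \cite[proof of Proposition~6.2]{Blurred}. Our main result is that it is almost everything.

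\begin{theorem}\label{main}
Let $V\subs G^n$ be rotund, and let $U$ be a non-empty Zariski open subset of $V$. Then $U$ contains a point $(z,ce^z)$ for every $c\in T^n$ outside a closed set of Hausdorff dimension at most $2n-2$.
\end{theorem}

Nothing is assumed about the shape of $V$, so the theorem covers systems with iterated exponentials in any number of variables. The bound $2n-2$ cannot be lowered in this generality, as one sees by removing a hypersurface from $\{0\}\times T^n$.

Our second result has no exceptional set. Call an irreducible variety $Z\subs\C^n$ of dimension $d$ \emph{nondegenerate} if $\dim LZ=\min(d,\rk L)$ for every integer matrix $L$.

\begin{theorem}\label{nondeg}
Let $V\subs G^n$ be an irreducible closed subvariety of dimension $n$ whose additive projection $Z$ is nondegenerate. Then $\{z\mid(z,e^z)\in V\}$ is Zariski dense in $Z$.
\end{theorem}

The cases $d=n$ and $d=1$ are the existence theorems of \cite{BM} and \cite{MM}, and the question of the intermediate dimensions is raised in \cite{MM}. A hypersurface is nondegenerate unless it is invariant under translation along a rational line, and every $Z$ becomes nondegenerate after a very general linear change of coordinates.

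We do not prove the full conjecture, or quasiminimality. When $Z$ is degenerate, the point $c=1$ may lie in the exceptional set of our proof.

Theorem~\ref{main} is proved as a Lefschetz theorem. If the equations have no solution, then the set on which all but one of them hold carries a non-zero relative cohomology class. We apply a sequence of coboundary maps to this class. Each of them is injective, by induction on $n$, but their composite vanishes by Morse theory. The use of Morse theory goes back to Andreotti and Frankel \cite{AF}. The resulting vanishing theorem is a transcendental analogue of the basic lemma of Beilinson and Nori \cite{Nori}, and the coboundary maps come from convolution on a torus, as in \cite{GL}. Section~1 describes the translates $c$ which we can treat, section~2 sets up the cohomology, and section~3 proves Theorem~\ref{main}. The proof of Theorem~\ref{nondeg} is independent, and occupies sections~4 and~5.

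\section{Diophantine translates}

Define $\delta:G^n\to T^n$ by $\delta(z,w)=we^{-z}$. Its logarithmic derivative is the vector of algebraic $1$-forms $\omega=(dw_j/w_j-dz_j)_{j\le n}$. If a variety is given with a morphism to $G^n$, we use the same letters $z,w,\delta,\omega$ for their pullbacks. For $t\in T^n$ we put $\|t\|=|\Log t|$, using the principal branch in each coordinate.

The first lemma is essentially in \cite{Blurred}, and it is our only use of rotundity.

\begin{lemma}\label{submersion}
If $V$ is rotund then $\delta$ is a submersion on a smooth dense Zariski open subset of $V$.
\end{lemma}
\begin{proof}
Let $n'$ be the generic rank of $\omega$ on $V$. The $\C$-derivations of $\C(V)$ on which $\omega$ vanishes form a space $\Delta$ of dimension $\dim V-n'$, and each of them is determined by its value on $z$. Let $C$ be their common field of constants, and let the $r$ rows of $L$ be a basis of $\{m\in\Z^n\mid m\cdot z\in C\}$. The coordinates of $Lz$ and $w^L$ lie in $C$, so $\td(C/\C)\ge r$ by rotundity. Ax's theorem \cite[Theorem~3]{Ax} gives $\td(\C(V)/C)\ge n-r+\dim\Delta$. Adding the two inequalities gives $n'\ge n$.
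\end{proof}

Fix a countable algebraically closed field $k\subs\C$. All $k$-varieties are taken to be quasi-projective. For an integer $N\ge2$ put $h_N=(N+|z|)^N$.

\begin{defn}\label{dioph}
Let $S$ be a smooth $k$-variety with a $k$-morphism to $G^r$. A point $c\in T^r$ is \emph{transverse} to $S$ if there is an $N$ with the following property. At each $p\in S$ where $\|\delta/c\|<1/h_N$, and for each $y\in\C^r$, there is a tangent vector $\xi\in T_pS$ with
\[\omega(\xi)=y\quad\text{and}\quad|dz(\xi)|\le h_N|y|.\]
A point $c\in T^n$ is \emph{Diophantine} if, for every surjective $L:\Z^n\to\Z^r$ with $r\ge1$, the point $c^L$ is transverse to every such $S$.
\end{defn}

If $c$ is Diophantine then so are all these points $c^L$. The next lemma is a quantitative form of Sard's theorem, in the spirit of \cite{YC}.

\begin{lemma}\label{Sard}
The points of $T^n$ which are not Diophantine form a set of Hausdorff dimension at most $2n-2$.
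\end{lemma}
\begin{proof}
There are only countably many $L$ and $S$, and each map $c\mapsto c^L$ is a product projection in suitable coordinates. So it is enough to fix $S\to G^r$ and to show that the points of $T^r$ which are not transverse to $S$ form a set of dimension at most $2r-2$.

For $\rho\ge1$, $0<\eps<1$ and $i\le r$, let $A_i(\rho,\eps)$ be the set of $p\in S$ such that $|z|\le\rho$, $|\Log w|\le2\rho$, and there is a unit vector $\lambda\in\C^r$ with $|\lambda_i|\ge r^{-1/2}$ and
\begin{equation}\label{critical}
|\lambda\cdot\omega(\xi)|\le\eps|dz(\xi)|\qquad\text{for all }\xi\in T_pS.
\end{equation}
Put $F=\Log w-z$. The sets $F(A_i(\rho,\eps))$ lie in balls of radius $3\rho$, and form a definable family in the o-minimal structure $\R_{\mathrm{an,exp}}$ \cite{DM}. The implied constants below do not depend on $\rho$ or $\eps$.

Intersect $F(A_i(\rho,\eps))$ with a complex line parallel to the $i$th axis. Any two points in one connected component of the intersection are joined by a definable path, and we can lift this path to $A_i(\rho,\eps)$ by definable choice, uniformly in all the parameters. The lift breaks into $O(1)$ pieces on which it is $C^1$ and the real coordinates of $z$ are monotone. So $\int|dz|=O(\rho)$ along it. On these pieces \eqref{critical} gives $|dF_i|\le r^{1/2}\eps|dz|$. Hence the component has diameter $O(\eps\rho)$.

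Now choose definably one point from each such component. The chosen points form a set of real dimension at most $2r-2$, which by \cite[Corollary~5.7]{YC} is covered by $O(\eps^{2-2r})$ balls of radius $\eps\rho$. Since $\delta=\exp F$, the $\eps$-neighbourhood $E(\rho,\eps)$ of $\bigcup_i\delta(A_i(\rho,\eps))$ is covered by $O(\eps^{2-2r})$ balls of radius $O(\eps\rho)$.

Suppose that $c$ is not transverse to $S$. For each $N$ there is a point $p$ at which $\|\delta/c\|<1/h_N$ and the balanced convex set $\{\omega(\xi)\mid|dz(\xi)|\le h_N\}$ omits a unit vector. Separating that vector from the set gives a unit vector $\lambda$ which satisfies \eqref{critical} with $\eps=1/h_N$. Let $\rho$ be the least power of $2$ with $\rho\ge N+|z(p)|$. For any fixed $a>1$ and all large $N$ we have $1/h_N\le\rho^{-a}$ and $|\Log w(p)|\le2\rho$. So $c\in E(2^m,2^{-am})$ for infinitely many $m$. The series
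\[\sum_m 2^{am(2r-2)}\,2^{-(a-1)mt}\]
converges when $t>(2r-2)a/(a-1)$, so the set of such $c$ has $t$-dimensional Hausdorff measure zero. Now let $a\to\infty$.
\end{proof}

\section{Systems and their cohomology}

The induction requires a larger class of equations than the one we start with.

\begin{defn}
A \emph{system} of rank $n\ge0$ and length $l\ge0$ consists of
\begin{enumerate}
\item a smooth equidimensional $k$-variety $U$, with a $k$-morphism to $G^n$ for which $\delta:U\to T^n$ is a submersion;
\item vectors $u_1,\dots,u_l\in\Z^n$ and non-empty finite sets $\Lambda_1,\dots,\Lambda_l\subs k^\times$; and
\item a Diophantine point $c\in T^n$.
\end{enumerate}
We put $P=U\times T^l$ and $B=\{(v,t)\in P\mid t_i\in\Lambda_i\text{ for some }i\}$, and define
\[f:P\to G^n,\qquad f(v,t)=\big(z(v),\,w(v)\,t_1^{u_1}\cdots t_l^{u_l}\big).\]
On $P$, the letters $z,w,\delta$ denote pullbacks under $f$. The \emph{solution set} of the system is $M=\{p\in P\mid\delta(p)=c\}$.
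\end{defn}

We abbreviate $H^j(M,M\cap B;\Q)$ to $H^j(M,B)$. It equals $H^j(M,\cJ)$, where $\cJ$ is the extension by zero of the constant sheaf $\Q$ on $P\minus B$.

We write $D^{\ge a}$ for the bounded complex-constructible complexes of sheaves which lie in degrees at least $a$ for the middle perversity. The following facts are standard. The first two are in \cite[\S\S4.1--4.2]{BBD} and \cite[\S10.3]{KS}.
\begin{description}
\item[P1] The constant sheaf on a complex manifold of dimension $a$ is in $D^{\ge a}$. The bounds add under external products, and pullback by a submersion of relative dimension $e$ raises the bound by $e$.
\item[P2] Let $g$ be an algebraic morphism, and consider algebraically constructible complexes. If the fibres of $g$ have dimension at most $e$, then $Rg_*$ takes $D^{\ge a}$ into $D^{\ge a-e}$. If $g$ is affine, then $Rg_!$ preserves $D^{\ge a}$.
\item[P3] Let $\cG\in D^{\ge a}$ on a complex manifold. Let $\psi$ be a smooth strictly plurisubharmonic exhaustion function which is Morse for a complex Whitney stratification adapted to $\cG$. Then $H^j(\{\psi>t_0\},\{\psi>t_1\};\cG)=0$ for $j<a$ and regular values $t_0<t_1$.
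\end{description}
The third is stratified Morse theory \cite[Part~II, \S6.A]{GM}, \cite[Chapters~5 and~6]{Schurmann}. At a critical point on a stratum of dimension $e$, the index of $-\psi$ is at least $e$, and the normal Morse data lie in degrees at least $a-e$.

\begin{lemma}\label{perverse}
For every system, $Rf_*\cJ\in D^{\ge n+l}$.
\end{lemma}
\begin{proof}
If $l=0$ then the fibres of $f$ lie in fibres of $\delta$, so they have dimension at most $\dim U-n$, and P1 and P2 apply.

Let $l\ge1$. Factor $f$ as the map $(f,t_l):P\to G^n\times\C^\times$ followed by the projection, and put $\mathcal C=R(f,t_l)_*\cJ$. Up to an automorphism of $G^n\times\C^\times$ over $\C^\times$, this is the external product of the complex for the system of length $l-1$ with the extension by zero of $\Q$ from $\C^\times\minus\Lambda_l$. So $\mathcal C\in D^{\ge n+l}$ by induction. Its direct image on $G^n\times\PP^1$ is also in $D^{\ge n+l}$, and vanishes along $G^n\times\Lambda_l$. Hence $Rf_*\cJ$ is the direct image with proper supports of an object of $D^{\ge n+l}$ under the affine morphism $G^n\times(\PP^1\minus\Lambda_l)\to G^n$.
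\end{proof}

By resolution of singularities, choose a smooth projective $k$-variety $\bar P$ containing $P$ as a dense open subset, such that $D=(\bar P\minus P)\cup\bar B$ is a simple normal crossing divisor and all the $z_j$ and $w_j$ extend to morphisms $\bar P\to\PP^1$. The Diophantine condition enters through the next lemma.

\begin{lemma}\label{retract}
For large $N$, the tube $P_N=\{p\in P\mid\|\delta/c\|<1/h_N\}$ has a retraction onto $M$ which takes $P_N\cap B$ into $B$.
\end{lemma}
\begin{proof}
Let $P'\subs\bar P$ be the open set on which $(z,w)$ takes values in $G^n$, so that $P'\to G^n$ is proper. Stratify $P'$ according to which components of $D$ pass through a point. Choose $N_0$ which satisfies Definition~\ref{dioph} for all the strata, and let $O\subs P'$ be given by $\|\delta/c\|<1/h_{N_0}$. On $O$ the function $F=\Log(\delta/c)$ has differential $\omega$.

A vector tangent to a stratum extends locally to a vector field tangent to all the strata. So near each point of $O$ there is a smooth family of linear maps $\sigma_p:\C^n\to T_pP'$, tangent to the strata, with $\omega\circ\sigma=\mathrm{id}$ and $|dz\circ\sigma|\le2nh_{N_0}$. These conditions are convex, so a partition of unity gives such a family on all of $O$.

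Starting from $p\in P_N$, follow the vector field $-\sigma(F(p))$ for unit time. Along the trajectory $F$ decreases linearly to $0$. As long as $z$ is within distance $1$ of $z(p)$, its speed is $O(h_{N_0}(p)/h_N(p))$, which is $O(1/N)$. So for large $N$ the trajectory remains in a compact subset of $O$, and it exists up to time $1$. It stays in one stratum. Its endpoint gives the retraction.
\end{proof}

We also need a criterion for a cohomology class to vanish. Let $n,s\ge1$, and let $\Omega=\C^n\times T^s$ have coordinates $(z,\zeta)$. Let $\iota:\Omega^\circ\to\Omega$ be the inclusion of the set on which no $\zeta_i$ equals $1$. The function
\[g(\zeta)=\sum_{i=1}^s\Big(\log|\zeta_i-1|-\tfrac12\log|\zeta_i|\Big)\]
is pluriharmonic on $\Omega^\circ$ and is $-\infty$ elsewhere. Given $\eps,C>0$, let $S\subs\Omega^\circ$ be the closed subset of $\Omega$ defined by
\begin{equation}\label{support}
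g(\zeta)\ge\eps\big(|\re z|+\|\zeta\|\big)-C\log(2+|z|).
\end{equation}

\begin{lemma}\label{Morse}
Let $\cG\in D^{\ge a}$ on $\Omega$, and put $\cG^\circ=\iota_!\iota^*\cG$. Then the natural map $H^j_S(\Omega,\cG)=H^j_S(\Omega,\cG^\circ)\to H^j(\Omega,\cG^\circ)$ is zero for $j<a$.
\end{lemma}
\begin{proof}
We first trade a little growth in the real directions for decay in the imaginary directions. This is an elementary case of the multiplier principle of \cite{BeM}. For large $A$, the Lipschitz function
\[\chi_0(x+iy)=\tfrac{\eps}{n}|x|-(C+1)\log\big|A+|x|+iy\big|\]
is subharmonic, because it is harmonic where $x\ne0$ and its $x$-derivative jumps upwards across $x=0$. Smoothing $\sum_j\chi_0(z_j)$ by convolution gives a smooth plurisubharmonic function $\chi$ with $\chi(z)\le\eps|\re z|-(C+1)\log(2+|z|)+O(1)$.

The function $\phi=\chi(z)-g(\zeta)$ is smooth and plurisubharmonic on $\Omega^\circ$. We extend it continuously by $+\infty$ to $\Omega$. On $S$ we have
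\[\phi\le-\eps\|\zeta\|-\log(2+|z|)+O(1),\]
so $K=S\cap\{\phi\ge b\}$ is compact for each $b\in\R$.

Let $\beta\in H^j_S(\Omega,\cG^\circ)$ with $j<a$, and fix $b$. Take a smooth strictly plurisubharmonic exhaustion $\psi_0\ge0$ of the Stein manifold $\Omega^\circ$, and a number $t_0>2$ with $\psi_0<t_0-2$ on $K$. Put $\psi=\psi_0+e^{m(\phi-b)}$, where $e^m>t_0+1$. Then
\[\psi<t_0\ \text{ on }S\cap\{\phi=b\},\qquad\psi>t_0\ \text{ on }\Omega^\circ\cap\{\phi>b+1\}.\]
After a small perturbation which preserves these inequalities, P3 applies to $\psi$, $t_0$, and some $t_1>t_0$ with $K\subs\{\psi\le t_1\}$.

Let $O$ be the complement in $\Omega$ of the compact set $\{\psi\le t_0\}$. Then $S\cap O$ is the disjoint union of the two closed subsets $K\cap O$ and $S\cap O\cap\{\phi\le b\}$ of $O$. Write $\beta|_O=\beta_1+\beta_2$ accordingly. The image of $\beta_1$ in $H^j(O,\cG^\circ)$ factors through the cohomology with supports in $\{t_0<\psi\le t_1\}$, which is zero by excision and P3. The class $\beta_2$ vanishes on the subset $\{\phi>b+1\}$ of $O$. So the image of $\beta$ in $H^j(\Omega,\cG^\circ)$ vanishes on $\{\phi>b+1\}$.

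Since $b$ was arbitrary, this image vanishes on every relatively compact open set. Now $\Omega$ is exhausted by relatively compact subanalytic open sets. Their cohomology groups are finite-dimensional, so $H^j(\Omega,\cG^\circ)$ is the inverse limit of those groups, and the image is zero.
\end{proof}

\section{The Proof of Theorem~\ref{main}}

We can \emph{extend} a system by a vector $b\in\Z^n$, by setting $u_{l+1}=b$ and $\Lambda_{l+1}=\{1\}$. Write $\zeta$ for the new coordinate and $(M',B')$ for the new pair. Then $M$ is the subset $\{\zeta=1\}$ of $M'$. Denoting the pullback of $B$ again by $B$, we have an exact sequence
\begin{equation}\label{sequence}
H^j(M',B)\longrightarrow H^j(M,B)\overset{\partial}{\longrightarrow}H^{j+1}(M',B').
\end{equation}

\begin{lemma}\label{kill}
For every system of rank $n\ge1$ and length $l$, there are non-zero vectors $b_1,\dots,b_s\in\Z^n$ such that, if $(M^+,B^+)$ is obtained by extending by each of them in turn, then $\partial^s:H^j(M,B)\to H^{j+s}(M^+,B^+)$ is zero for $j<l$.
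\end{lemma}
\begin{proof}
Let $E_1,\dots,E_{s-n}$ be the components of $\bar P\minus P$ along which some $w_j$ has a zero or a pole. Let $b_i$ be the vector of orders of $w_1,\dots,w_n$ along $E_i$, and let $\nu_i\le1$ be the norm of the canonical section of $\cO(E_i)$ for a Hermitian metric. For the last $n$ indices $i$, let the $b_i$ be the standard basis of $\Z^n$ and put $\nu_i=1$. Then on $P$ we have
\begin{equation}\label{size}
(\log|w_j|)_{j\le n}=\sum_ib_i\log\nu_i+O(1).
\end{equation}
The new solution set is
\[M^+=\{(p,\zeta)\in P\times T^s\mid\delta(p)\,\zeta_1^{b_1}\cdots\zeta_s^{b_s}=c\}.\]

\emph{Step 1: scaling near the boundary.} Choose a smooth tubular neighbourhood of $E_i$ in which every other component of $D$ is a union of fibres. For instance, use the exponential map of a connection for which the components are totally geodesic, along a splitting of the normal bundle tangent to the other components. Both exist by partitions of unity.

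Let $x$ be a normal vector at $e\in E_i$. If $y$ is a local equation of $E_i$, its value at the corresponding point of the neighbourhood is $dy(x)(1+O(|x|))$. If $y$ is a local equation of another component, its value is $y(e)(1+O(|x|))$, since the difference from $y(e)$ is smooth and vanishes both for $x=0$ and for $y(e)=0$.

Scalar multiplication in the normal bundle gives continuous maps $(\zeta,p)\mapsto\theta_i(\zeta)p$, defined for $\zeta\in\C^\times$ and $p\in P$ whenever $\lambda=(1+|\zeta|)\nu_i(p)$ is small. They preserve $P$ and $B$. We let $\theta_i(1)$ be the identity on all of $P$. The point $p'=\theta_i(\zeta)p$ is at distance $O(\lambda)$ from $p$ in $\bar P$, and $\nu_{i'}(p')/\nu_{i'}(p)=1+O(\lambda)$ for $i'\ne i$. Locally each $w_j$ is a unit times a monomial in the equations $y$, and each $z_j$ is Lipschitz as a map to $\PP^1$. So
\begin{equation}\label{scaling}
w(p')=\zeta^{b_i}w(p)(1+O(\lambda)),\qquad|z(p')-z(p)|=O\big(\lambda(1+|z(p)|)^2\big),
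\end{equation}
provided that the last bound is small.

\emph{Step 2: extending a class.} Take $N$ as in Lemma~\ref{retract}, take $N'$ much larger, and put $\eta=1/h_{N'}$. Define open subsets of $M^+$ by
\[W_i=\{|\zeta_i-1|<\eta\}\cup\{(1+|\zeta_i|)\nu_i<\eta\},\qquad W=W_1\cap\dots\cap W_s.\]
Let $\kappa:\R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $(p,\zeta)\in W$ put
\[\zeta_i'=1+\kappa\big(\nu_i(p)/\eta(p)\big)(\zeta_i-1),\qquad\Theta(p,\zeta)=\theta_s(\zeta_s')\cdots\theta_1(\zeta_1')\,p.\]
We have $\zeta_i'/\zeta_i=1+O(\eta)$, and either $\zeta_i'=1$ or $(1+|\zeta_i'|)\nu_i(p)\le6\eta$. So $\Theta$ is well defined and continuous. By \eqref{scaling} and the equation of $M^+$, both $|z(\Theta)-z(p)|$ and $\|\delta(\Theta)/c\|$ are $O(\eta(1+|z(p)|)^2)$. Thus $\Theta$ maps $W$ into $P_N$. It respects $B$ and is the identity on $M$. Composing it with the retraction of Lemma~\ref{retract}, we see that every $\alpha\in H^j(M,\cJ)$ extends to $H^j(W,\cJ)$. Here $\cJ$ also denotes its pullback to $M^+$.

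Put $S'=M^+\minus\bigcup_iW_i$. The Mayer--Vietoris complex
\[R\Gamma(M^+,\cJ)\to\bigoplus_iR\Gamma(W_i,\cJ)\to\dots\to R\Gamma(W,\cJ)\]
computes $H^*_{S'}(M^+,\cJ)$. It maps by restriction to the corresponding complex for the closed sets $\{\zeta_i=1\}\subs W_i$. That complex computes $H^*(M^+,B^+)$, and the inclusion of its last term induces $\pm\partial^s$. Hence $\partial^s\alpha$ comes from $H^{j+s}_{S'}(M^+,\cJ)$.

\emph{Step 3: the support.} On $S'$ we have $|\zeta_i-1|\ge\eta$ for all $i$, and so
\[g(\zeta)\ge\tfrac12\|\zeta\|-O(\log(2+|z|)).\]
We also have $\nu_i\ge\eta/(1+|\zeta_i|)$ there. By \eqref{size} and the equation of $M^+$, this gives
\[|\re z|=O\big(\|\zeta\|+\log(2+|z|)\big).\]
So the map $\pi:M^+\to\Omega$, $(p,\zeta)\mapsto(z(p),\zeta)$, takes $S'$ into a set $S$ of the form \eqref{support}.

Now $\pi$ is the base change of $f$ by the map
\[\mu:\Omega\to G^n,\qquad\mu(z,\zeta)=(z,\,ce^z\zeta_1^{-b_1}\cdots\zeta_s^{-b_s}).\]
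Since the $b_i$ span $\Z^n$, this is a submersion of relative dimension $s-n$. So $\cG=R\pi_*\cJ$ equals $\mu^*Rf_*\cJ$, and it lies in $D^{\ge l+s}$ by Lemma~\ref{perverse} and P1. The map from $H^{j+s}_{S'}(M^+,\cJ)$ to $H^{j+s}(M^+,B^+)$ factors as
\[H^{j+s}_{S'}(M^+,\cJ)\to H^{j+s}_S(\Omega,\cG)\to H^{j+s}(\Omega,\cG^\circ)\to H^{j+s}(M^+,B^+).\]
For $j<l$ the middle map is zero, by Lemma~\ref{Morse}.
\end{proof}

\begin{prop}\label{vanishing}
For every system of length $l$, we have $H^j(M,B)=0$ for $j<l$.
\end{prop}
\begin{proof}
We use induction on the rank $n$, for all lengths at once. If $n=0$ then $(M,B)$ is the product of $U$ with the pairs $(\C^\times,\Lambda_i)$. Each of these pairs has $H^0=0$, so the K\"unneth formula applies.

Let $n\ge1$. We claim that the map $\partial$ in \eqref{sequence} is injective whenever $b\ne0$ and $j<l$. After a change of basis of $\Z^n$, we may assume that $b=(0,\dots,0,m)$ with $m\ge1$. Define a system of rank $n-1$ and length $l$ as follows. Its variety is the \'etale cover $\{(v,y)\mid y^m=w_n(v)\}$ of $U$. Its morphism, its point and its vectors are obtained by deleting the $n$th coordinates from $(z,w)$, from $c$ and from the $mu_i$. Its finite sets are $\{t\mid t^m\in\Lambda_i\}$. Let $(\tilde M,\tilde B)$ be the resulting pair, and fix a root $c_n^{1/m}$. The formula
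\[(v,y,t)\longmapsto\Big(v,\ t_1^m,\dots,t_l^m,\ \frac{c_n^{1/m}e^{z_n(v)/m}}{y\,t_1^{u_{1n}}\cdots t_l^{u_{ln}}}\Big)\]
defines a finite surjective covering map $\tilde M\to M'$, under which the preimage of $B$ is $\tilde B$. Our coefficients are rational, so $H^j(M',B)$ embeds in $H^j(\tilde M,\tilde B)$, which is zero by induction. That proves the claim.

The claim applies equally to the extended systems, since $j+i<l+i$. So the map $\partial^s$ of Lemma~\ref{kill} is both injective and zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{submersion} we may shrink $U$ so that it is smooth and $\delta:U\to T^n$ is a submersion. Then $\delta(U)$ is open. Choose $k$ so that $U$ is defined over $k$. By Lemma~\ref{Sard}, it is enough to show that $\delta(U)$ contains every Diophantine point $c$.

We prove this by induction on $n$, for every non-empty $U$ as in the definition of a system. The case $n=0$ is trivial. For $n\ge1$, take the system of length $1$ with $u_1=(0,\dots,0,1)$ and $\Lambda_1=\{1\}$. Its solution set $M$ is isomorphic to $\{v\in U\mid\delta_j(v)=c_j\text{ for }j<n\}$, which is non-empty by induction. By Proposition~\ref{vanishing} we have $H^0(M,B)=0$, so $M$ meets $B$. A point of $M\cap B$ is a point $v\in U$ with $\delta(v)=c$.
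\end{proof}

\section{B\'ezout identities}

For the rest of the paper $V$ and $Z$ are as in Theorem~\ref{nondeg}, and $d=\dim Z$. If there were too few solutions, the equations would satisfy a B\'ezout identity whose coefficients are Laplace transforms of distributions. In this section we show that no such identity exists. Ideals of exponential polynomials in rings of this kind were studied by Berenstein and Yger \cite{BY}. We decompose the distributions along a periodic hyperplane arrangement. The arrangement and its line bundles come from Bondal's work on toric varieties \cite{Bondal}; see also \cite{FLTZ}.

For a closed set $\Pi\subs\R^n$, let $\cE(\Pi)$ be the space of compactly supported distributions with support in $\Pi$. We identify a distribution $\mu$ with the entire function $\langle\mu,e^{x\cdot z}\rangle$ of $z$. Then $\cE=\cE(\R^n)$ is a ring, and the support of a product lies in the sum of the supports. We have $\cE(\{0\})=\C[z]$. We make $\cE$ an algebra over $\C[w^{\pm1}]$ by $w\mapsto e^z$, so that $w^m$ acts as translation by $m$. We use two facts.
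\begin{description}
\item[E1] If $\Pi$ and $\Pi'$ are finite unions of polytopes, then $\cE(\Pi\cup\Pi')=\cE(\Pi)+\cE(\Pi')$, because such sets are regularly situated \cite[Chapter~VII, \S1]{Malgrange}.
\item[E2] A compactly supported distribution with support in an affine subspace is, uniquely, a finite sum of transverse derivatives of distributions on that subspace, and their supports lie in its support \cite[Theorem~2.3.5]{Hormander}.
\end{description}

Let $X$ be a smooth projective toric variety with torus $T^n$. It is covered by charts isomorphic to $\C^n$, whose coordinates are monomials $w^{m_1},\dots,w^{m_n}$. We label such a chart $X_\tau$, where $\tau\subs\R^n$ is the cone spanned by $m_1,\dots,m_n$. Let $I_\tau$ be the ideal of all elements of $\C[z,w^{m_1},\dots,w^{m_n}]$ which vanish on $V$.

\begin{prop}\label{Bezout}
There is a chart $X_\tau$ such that every polynomial $q(z)$ in the ideal $I_\tau\,\cE(\tau)$ of $\cE(\tau)$ vanishes on $Z$.
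\end{prop}

The proof needs some notation. Let $K$ be an algebraic closure of $\C(Z)$, and let $a\in Z(K)$ be the generic point. Choose a component of the fibre of $V$ over $a$. It has dimension $n-d$. Let $Y$ be a smooth projective variety over $K$ which maps birationally onto the closure of this component in $X_K$, and on which the preimage $E$ of the toric boundary is a simple normal crossing divisor. For $x\in\R^n$ put $D_x=\sum_jx_j\dv(w_j)$, a real divisor supported on $E$.

Cut $\R^n$ by all the hyperplanes on which a coordinate $x_j$, or a non-constant coefficient of $D_x$, takes an integer value. This partitions $\R^n$ into \emph{cells}, which are relatively open rational polytopes. There are finitely many of them modulo $\Z^n$. For a cell $\sigma$, the line bundle $\cL_\sigma=\cO_Y(\lfloor D_x\rfloor)$ does not depend on $x\in\sigma$. Let $L_\sigma$ be a matrix whose rows are a basis for the integer vectors parallel to $\sigma$.

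\begin{lemma}\label{KV}
We have $H^j(Y,\cL_\sigma)=0$ for $j<\dim\sigma-d$.
\end{lemma}
\begin{proof}
Choose a birational morphism $Y'\to Y$, with $Y'$ smooth and projective and the preimage of $E$ a simple normal crossing divisor, such that the coordinates of $w^{L_\sigma}$ are morphisms $Y'\to\PP^1$. Let $D'_x$ be the pullback of $D_x$. Choose a rational point $x\in\sigma$ at which no coefficient of $D'_x$ that varies on $\sigma$ is an integer. The line bundles $\cO_Y(\lfloor D_x\rfloor)$ and $\cO_{Y'}(\lfloor D'_x\rfloor)$ have the same cohomology. This is the Serre dual of \cite[Lemma~9.2.19 and Theorem~9.4.1]{Lazarsfeld}.

Let $A$ be the sum of the polar divisors of the coordinates of $w^{L_\sigma}$. It is base point free. Its Iitaka dimension $\kappa$ is the dimension of the image of $w^{L_\sigma}$, so
\[\kappa\ge(n-d)-(n-\dim\sigma)=\dim\sigma-d.\]
By the choice of $x$, every component of $A$ occurs in the fractional part $\Delta$ of $D'_x$. Since $D'_x\sim_\Q0$, for small rational $\eps>0$ we have
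\[-\lfloor D'_x\rfloor\sim_\Q\eps A+(\Delta-\eps A),\]
where the last divisor has simple normal crossing support and coefficients in $[0,1)$. For a divisor of this form, the Kawamata--Viehweg theorem gives $H^j(Y',\cO(\lfloor D'_x\rfloor))=0$ for $j<\kappa$. (For big $A$ this is \cite[Theorem~9.1.18]{Lazarsfeld}. The general case follows by restricting to general sufficiently ample hypersurfaces.)
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Bezout}]
For a non-empty Zariski open set $O\subs Y$, let $\cR(O)$ be the subspace of $K(Y)\otimes_{\C[w^{\pm1}]}\cE$ spanned by the elements $g\otimes\mu$ such that
\[\dv(g)+D_x\ge0\text{ on }O\qquad\text{for all }x\text{ in the support of }\mu.\]
Since $D_x$ is additive in $x$, this is a subring, and it contains $\cO_Y(O)[z]$.

Choose vector spaces $C_\sigma$ with $\cE(\bar\sigma)=\cE(\partial\sigma)\oplus C_\sigma$, compatibly with translation by $\Z^n$. If $\Pi$ is a closed union of cells, then $\cE(\Pi)=\bigoplus_{\sigma\subs\Pi}C_\sigma$. Indeed the $C_\sigma$ span by E1, and they are independent, as one sees by looking near a cell of largest dimension in a relation. For each non-zero $g$, the set of $x$ with $\dv(g)+D_x\ge0$ on $O$ is a closed union of cells. It follows that
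\[\cR=\bigoplus_\sigma\cL_\sigma\otimes_\C C_\sigma,\]
where $\sigma$ runs over representatives of the cells modulo $\Z^n$. In particular $\cR$ is a sheaf. List the representatives in order of increasing dimension, starting with $\{0\}$. Multiplication by $z_j$ does not enlarge supports, so the partial sums filter $\cR$ by $\cO_Y[z]$-submodules. The first is $\cO_Y[z]$, and the graded pieces are $\cL_\sigma\otimes_\C Q_\sigma$, where $Q_\sigma=\cE(\bar\sigma)/\cE(\partial\sigma)$.

Let $\mathcal K$ be the Koszul complex of $z_1-a_1,\dots,z_n-a_n$ on $\cR$, placed in degrees $-n$ to $0$. Its graded piece for $\sigma$ has hypercohomology
\[\bigoplus_{j-i=m}H^j(Y,\cL_\sigma)\otimes_K\Tor_i^{\C[z]}(K,Q_\sigma)\]
in degree $m$, where $z$ acts on $K$ as $a$. By E2, the module $Q_\sigma$ is obtained by extension of scalars from a module over the polynomial ring $\C[L_\sigma z]$ of derivatives along $\sigma$. Over that ring, $K$ is a vector space over the residue field at the generic point of $L_\sigma Z$. So the Tor groups vanish when $i$ exceeds the codimension of $L_\sigma Z$, which by nondegeneracy is $\max(0,\dim\sigma-d)$. By Lemma~\ref{KV}, no graded piece has hypercohomology in negative degree. Therefore the group $H^0(Y,\cO_Y)=K$, which comes from the first piece, embeds in $\mathbb H^0(Y,\mathcal K)$.

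So $\mathcal K$ is not exact, and there is a point $y\in Y$ for which the ring $\cR_y/(z-a)$ is non-zero. Let $X_\tau$ be a chart containing the image of $y$. Then $D_x\ge0$ near $y$ for all $x\in\tau$, so $\mu\mapsto1\otimes\mu$ is a ring homomorphism $\cE(\tau)\to\cR_y/(z-a)$. For $p\in I_\tau$, it sends $p(z,e^z)$ to $p(a,w)=0$. If $q$ does not vanish on $Z$, it sends $q(z)$ to the unit $q(a)$. Hence $q\notin I_\tau\,\cE(\tau)$.
\end{proof}

\section{The Proof of Theorem~\ref{nondeg}}

We choose $X$ to suit $V$, as Gallinaro does in the linear case \cite{Gallinaro}. By \cite[Theorem~1.2 and Proposition~2.5]{Tevelev}, there is a smooth projective toric variety $X$ in which the closure of the generic fibre of $V\to Z$ meets each torus orbit of codimension $i$ in dimension at most $n-d-i$. Let $\bar V$ be the closure of $V$ in $\C^n\times X$. The fibres of $\bar V$ over some dense Zariski open set $Z^\circ\subs Z$ have the same property, so
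\begin{equation}\label{proper}
\dim\{t\in T^n\mid(z,tx)\in\bar V\}\le n-d\qquad\text{for all }z\in Z^\circ\text{ and }x\in X.
\end{equation}
Let $\C^n$ act on $\C^n\times X$ by $s\cdot(z,x)=(z+s,e^sx)$. The graph $\Gamma$ of exponentiation is one orbit.

\begin{lemma}\label{isolated}
After shrinking $Z^\circ$, for every $v\in\bar V$ over $Z^\circ$ the point $0$ is isolated in $\{s\in\C^n\mid s\cdot v\in\bar V\}$.
\end{lemma}
\begin{proof}
Suppose this fails for $v=(z,x)$ with $z\in Z^\circ$. Then the set contains an irreducible analytic curve germ $\gamma$ through $0$. Let $\ker L$ be the smallest subspace of $\C^n$ which is defined over $\Q$ and contains $\gamma$, and put $r=\rk L$. Let $A\subs Z$ be the Zariski closure of $z+\gamma$. By Ax's theorem, the Zariski closure of $\{(s,e^s)\mid s\in\gamma\}$ has dimension at least $n-r+1$. By \eqref{proper}, it has dimension at most $\dim A+n-d$. Hence $\dim A>\max(0,d-r)$.

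Now $A$ lies in a fibre of $L|_Z$, and by nondegeneracy the generic fibre has dimension $\max(0,d-r)$. So $z$ lies in the proper Zariski closed set $Z_L\subs Z$ on which the local fibre dimension is larger than this.

The set of all $z$ which arise in this way is globally subanalytic, so it is a finite union of connected real analytic manifolds \cite{DM}. There are countably many $Z_L$, so by Baire's theorem and analytic continuation each of these manifolds lies in a single $Z_L$. We remove those finitely many $Z_L$ from $Z^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nondeg}]
Suppose that the set of $z$ with $(z,e^z)\in V$ is not Zariski dense in $Z$. Choose a polynomial $q(z)$ which vanishes on this set and on $Z\minus Z^\circ$, but not on $Z$. Put $W=\bar V\cap\{q\ne0\}$, so that $W\cap\Gamma=\emptyset$.

The action gives a holomorphic map $\C^n\times W\to\C^n\times X$ from a space of pure dimension $2n$ to a manifold of the same dimension. Its fibres are discrete by Lemma~\ref{isolated}, so it is open. Let $\Sigma$ be the complement of $\{s\cdot v\mid|s|<1,\ v\in W\}$. Then $\Sigma$ is closed and globally subanalytic, and it is disjoint from $W$. It contains $\Gamma$, because $\Gamma$ is an orbit which misses $W$.

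Fix a chart $X_\tau$ with coordinates $x=(w^{m_1},\dots,w^{m_n})$, and let $p=(p_1,\dots,p_t)$ be generators of $I_\tau$, with $t>n$. On the closed set $\Sigma\cap(\C^n\times X_\tau)$, the polynomial $q$ vanishes wherever $p$ does. The \L ojasiewicz inequality for globally subanalytic sets \cite{DM} therefore gives $|q|^N\le C(2+|z|+|x|)^N|p|$ on this set, for some $C$ and $N$. Restricting to $\Gamma$, we get
\[|q(z)|^N\le C\,H(z)^N\,|p(z,e^z)|\quad\text{on }\C^n,\qquad\text{where }H=2+|z|+\sum_i|e^{m_i\cdot z}|.\]

We now regard the $p_i$ as entire functions of $z$. Skoda's division theorem \cite[Th\'eor\`eme~1]{Skoda} says that if $\phi$ is plurisubharmonic and $g$ is entire with $\int|g|^2|p|^{-4n-2}e^{-\phi}<\infty$, then $g=\sum_ip_ig_i$ for entire functions $g_i$ with $\int|g_i|^2|p|^{-4n}e^{-\phi}<\infty$. Apply it with $g=q^{(2n+1)N}$, taking $\phi$ to be a large multiple of $\log H$. By the mean value inequality, each $g_i$ is bounded by a power of $H$. By the Paley--Wiener--Schwartz theorem \cite[Theorem~7.3.1]{Hormander}, each $g_i$ is then the transform of a distribution supported in a multiple of the simplex with vertices $0,m_1,\dots,m_n$. So $g_i\in\cE(\tau)$.

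Thus for every chart some power of $q$ lies in $I_\tau\,\cE(\tau)$. This contradicts Proposition~\ref{Bezout}.
\end{proof}

\end{document}
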